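\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\gr}{gr}
\begin{document}
\title[Syntomic cohomology and Morava $K$-theories]
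{Syntomic cohomology and moduli of associative Morava $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $A_\infty$ multiplications on $2$-periodic Morava $K$-theory at every height and every prime, both over the Lubin--Tate spectrum and over the sphere. The Hochschild cohomology of such a ring spectrum is given by a regular local ring $Z$ carrying a formal group $G$. We construct a class in the syntomic cohomology group $H^1_{\syn}(Z,T_pG(1))$, show that together with $Z$ and $G$ it is a complete invariant, and determine which classes occur. At height one this says that the $KU$-algebra structures on $KU/p$ are classified by elements of $K_3$ of $p$-adic fields.
\end{abstract}
\maketitle

\section{Introduction}

Robinson \cite{Rob} showed that Morava $K$-theory can be made into an $A_\infty$ ring spectrum, and that the construction involves uncountably many choices. Lazarev \cite{Laz} asked for a classification of the resulting structures, singling out the $KU$-algebra structures on $KU/p$ as the first case; see also \cite[Problem 3.3]{BaL}. He solved an algebraic model of the problem. In that model an $A_\infty$ structure on a two-cell complex over a ring $R$ is a power series $u(t)$, equivalences are substitutions, and Hochschild cohomology is $R[[t]]/(u'(t))$.

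Two pieces of work come closest to the topological problem. Angeltveit \cite{An1,An2} enumerated the structures by obstruction theory. He showed that Hochschild cohomology is a quotient of a power series ring by relations that vary with the structure, and that for $KU/p$ it is an extension of $\Zp$ of degree at most $p-1$. Hopkins and Lurie \cite{HL} showed that every Morava $K$-theory over a Lubin--Tate spectrum is a Thom spectrum over a torus, and computed the Brauer group of a Lubin--Tate spectrum at odd primes up to filtration. For the description of $KU/p$ as a Thom spectrum see also \cite{Bas}. Neither approach supplies an algebraic invariant which decides whether two structures are equivalent.

Our aim is to give such an invariant and to find its range. Let $E$ be a Lubin--Tate spectrum of height $n$, let $(R,\fm)$ be the local ring $\pi_0E$, and let $G$ be its formal group. Following \cite{HL}, call an $A_\infty$-$E$-algebra $A$ \emph{atomic} if the unit induces an isomorphism $\pi_*E/\fm\cong\pi_*A$. The degree zero Hochschild cohomology of $A$ is a regular local $R$-algebra $(Z,\fn)$. We attach to $A$ a class
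$$\xi_A\in H^1_{\syn}(Z,T_pG(1))$$
in the syntomic cohomology of $Z$ with coefficients in the twisted Tate module of $G$. Every class in this group has a leading term in $\mathrm{Lie}(G)\otimes\fm/\fm^2\otimes\fn/\fn^2$, and we call the class nondegenerate if this tensor is a perfect pairing. Our main result, Theorem \ref{main}, is that \emph{$A\mapsto(Z,\xi_A)$ is an equivalence from the homotopy category of atomic $E$-algebras to the groupoid of complete regular local $R$-algebras with residue field $R/\fm$ equipped with a nondegenerate class.} Theorem \ref{sphere} removes the reference to $E$: it classifies all $A_\infty$ ring spectra of finite height with homotopy ring $k[u^{\pm1}]$, where $|u|=2$ and $k\subset\overline{\mathbb F}_p$. At height one $Z$ is the ring of integers of a $p$-adic field $L$, and the group above is $K_3(L;\Zp)$.

The link between the two subjects is the following. A presentation of $A$ as a Thom spectrum produces units $f_1,\dots,f_n$ of $R[[t_1,\dots,t_n]]$ with $Z=R[[t]]/(f_1-1,\dots,f_n-1)$. They play the part of Lazarev's $u'(t)$. We prove that a system of units comes from a Thom spectrum exactly when
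$$\{f_1,t_1\}+\dots+\{f_n,t_n\}=0,$$
where the braces denote a cup product of Kummer classes for $\mathbb G_m$ and $G$. On $Z$ this sum vanishes for a second reason, since there $f_i=1$. The two reasons differ by the class $\xi_A$.

Several ideas are borrowed from other contexts. For $G=\widehat{\mathbb G}_m$ the equation above is a version of the $K_2$-Lagrangian condition of Kontsevich and Soibelman \cite{KS}. Classes in $K_3$ attached to critical points, and $p$-adic dilogarithms at roots of unity, appear in \cite{GSWZ}. The pair $(Z,\xi)$ is an arithmetic counterpart of a d-critical locus in the sense of Joyce \cite{Joy}.

Sections 2 and 3 are algebraic and contain what we need about syntomic cohomology. Section 4 treats Thom spectra, and Section 5 proves the criterion just stated. The classification is obtained in Section 6 and made explicit at height one in Section 7.

\medskip
{\bf Notations and conventions.} Throughout, $p$ is any prime, $k$ is a perfect field of characteristic $p$, and $E$ is the Lubin--Tate spectrum of a one-dimensional formal group $\Gamma$ of height $n<\infty$ over $k$. We regard $G$ both as a formal group, with a fixed coordinate, and as a $p$-divisible group over $R$. Cotangent complexes and derived de Rham complexes are $p$-completed. We write $R[t]_d$ for the forms of degree $d$ in variables $t=(t_1,\dots,t_m)$, and $THH_E(A)$ for topological Hochschild \emph{cohomology}.

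\section{Preliminaries}

We use the Nygaard complete absolute prismatic cohomology $\Prism_B$ of a quasisyntomic ring $B$, with its Nygaard filtration $N^{\geq i}$ and Breuil--Kisin twists $\{i\}$; see \cite{BMS,BL}. A vector bundle $F$-gauge $\mathcal V$ over $B$ assigns to each quasiregular semiperfectoid $B$-algebra $S$ a filtered module over $N^{\geq\bullet}\Prism_S$, together with a Frobenius. This module is a retract of a finite sum of shifts of $N^{\geq\bullet}\Prism_S$. The complex $R\Gamma_{\syn}(B,\mathcal V)$ is obtained by quasisyntomic descent from the fibre of
$$\can-\varphi:\Fil^0\mathcal V\to\mathcal V.$$
For $\mathcal V=\cO\{i\}$ it is denoted $\Zp(i)(B)$. We shall use four known facts.

\smallskip
(A) \emph{Dieudonn\'e theory} \cite{ALB,Mon}. A $p$-divisible group $H$ over $B$ has a covariant $F$-gauge $\cE(H)$, which is a vector bundle and is compatible with base change. One has $\cE(\mu_{p^\infty})=\cO\{1\}$ and $R\Gamma_{\syn}(B,\cE(H))=R\Gamma_{\mathrm{qsyn}}(B,T_pH)$. In characteristic $p$ the gauge recovers the Dieudonn\'e crystal with its Hodge filtration. Put $\cE=\cE(G)$, $\fl=\mathrm{Lie}(G)$ and $\fw=\omega_{G^\vee}$; the last two are free $R$-modules of ranks $1$ and $n-1$. Then $\Fil^{-1}\cE=\cE$ and $\cE/\Fil^0=\fl\otimes\cO$, and $\Fil^0/\Fil^1$ is an extension of $\fw\otimes\cO$ by $\fl\otimes(N^{\geq1}\Prism/N^{\geq2}\Prism)$.

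\smallskip
(B) \emph{De Rham comparison} \cite[\S5.5, \S7.6]{BL}. There is an equivalence of filtered algebras $\Prism_B/N^{\geq2}\simeq\dR_{B/\Zp}/\Fil^2$. The Chern class $c_1(f)\in H^1(\Zp(1)(B))$ of a unit $f$ maps to $d\log f$ in $H^1(N^{\geq1}/N^{\geq2})=H^0(L_{B/\Zp})$, up to a conventional sign.

\smallskip
(C) \emph{Filtrations} \cite[\S10]{AKN1}, \cite[\S2.2]{AKN2}. By a \emph{weighted ring} we mean the quotient of $W(k')[[x_1,\dots,x_r]]$, with $k'$ perfect and the variables given weights $\geq0$, by a sequence whose leading forms are a regular sequence. An example is a complete regular local ring with perfect residue field of characteristic $p$, with weights given to a regular system of parameters. For a weighted ring $B$ the complexes $N^{\geq i}\Prism_B\{j\}$ carry natural complete multiplicative filtrations $F^0\supset F^1\supset\cdots$. The graded pieces are the homogeneous components of the corresponding complexes for $\gr B$, and $\varphi$ carries $F^d$ to $F^{pd}$.

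If $B$ is an $R$-algebra, the same holds with coefficients in a vector bundle $F$-gauge over $R$. Indeed, one constructs the filtration for $B\widehat\otimes_RS$, where $S$ is trivially filtered and runs through the \v Cech nerve of a quasiregular semiperfectoid cover of $R$, and then descends. Completeness is checked as in \cite{AKN2} on the Nygaard graded pieces, which are built from finitely many derived exterior powers of $L_{B/\Zp}$.

\smallskip
(D) \emph{\'Etale comparison} \cite[Theorem 1.8]{BM}. Let $B$ be regular, $p$-complete and $p$-torsion free. Then $H^j(\mathbb Z/p^r(2)(B))\to H^j_{\text{\'et}}(B[1/p],\mu_{p^r}^{\otimes2})$ is bijective for $j\leq1$ and injective for $j=2$. By the Steinberg relations in \'etale cohomology, the classes $c_1(1-x)c_1(x)$ and $c_1(-x)c_1(x)$ in $H^2(\Zp(2)(B))$ are therefore divisible by every power of $p$ whenever they are defined.

\begin{defi}
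For a quasisyntomic $R$-algebra $B$ put $C(B)=R\Gamma_{\syn}(B,\cE\{1\})$. Its cohomology groups are denoted $H^i_{\syn}(B,T_pG(1))$, or $H^i(B)$ for short.
\end{defi}

Although $C(B)$ is an absolute theory, its graded pieces involve only differentials relative to $R$. This is where the universality of $G$ enters.

\begin{prop}\label{graded}
For a weighted $R$-algebra $B$ and $d\geq1$, the complex $\gr^dC(B)$ is naturally the component of weight $d$ of
$$\fl\otimes_R(\dR_{\gr B/R}/\Fil^2)[-1].$$
\end{prop}

\begin{proof}
Put $D(A)=R\Gamma(A,\cE\{1\}/\Fil^0)$. Since $\varphi$ vanishes on $\gr^d$, we have $\gr^dC(B)=D(\gr B)_d[-1]$. The Breuil--Kisin twist is canonically trivial modulo $N^{\geq1}$. So by (A) and (B) the complex $D(A)$ is a filtered module over $\dR_{A/\Zp}$ with two graded pieces: a quotient $\fl\otimes A$, and a subobject
$$D^1(A)=\mathrm{fib}(\fw\otimes A\to\fl\otimes L_{A/\Zp}).$$
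The arrow here is $A$-linear and natural in $A$.

For $A=R$ the arrow is a map between free modules of rank $n-1$. Modulo $p$ it is the map induced on the Hodge graded pieces by the connection of the Dieudonn\'e crystal, that is, the Kodaira--Spencer map. It is an isomorphism because $G$ is a universal deformation. Hence $D^1(R)=0$, and $\dR_{R/\Zp}$ acts on $D(R)=\fl$ through $R$. Multiplication now gives a filtered map
$$\fl\otimes_R\dR_{A/R}=D(R)\otimes_{\dR_{R/\Zp}}\dR_{A/\Zp}\longrightarrow D(A).$$
On the first graded piece it is the identity. On the second it is the equivalence $\fl\otimes L_{A/R}[-1]\simeq D^1(A)$ given by the transitivity triangle.
\end{proof}

\begin{prop}\label{vanish}
Let $k'$ be a finite extension of $k$, and let $B$ be $k'$ or $k'[[s]]$, regarded as an $R$-algebra through $k$. Then $C(B)=0$.
\end{prop}

\begin{proof}
Since $\Omega^2_B=0$, the divided Frobenius $\varphi_i:N^{\geq i}\Prism_B\to\Prism_B$ is an equivalence for $i\geq1$; see \cite[\S8.1]{BMS}. Let $M$ be the covariant Dieudonn\'e module of $\Gamma$. There are a decomposition $M=M_1\oplus M_2$ and a semilinear automorphism $\Psi$ of $M$ such that
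$$R\Gamma(B,\Fil^0\cE\{1\})=(M_1\otimes N^{\geq1}\Prism_B)\oplus(M_2\otimes N^{\geq2}\Prism_B),$$
with $\varphi=\Psi\otimes\varphi_i$ on the $i$th summand. Thus $\varphi$ is an equivalence, and
$$\can\circ\varphi^{-1}=V\otimes(\can\circ\varphi_1^{-1}),\qquad V=(1\oplus p)\Psi^{-1}.$$
Here $V$ is the Verschiebung of $M$. It is nilpotent modulo $p$ because $\Gamma$ is connected. So $\can-\varphi$ is an equivalence.
\end{proof}

\section{Symbols}

Let $P=R[[t_1,\dots,t_m]]$, with weights assigned to the variables, and let $\Omega$ be the free $\gr P$-module on the $dt_i$. Consider a filtered surjection $P\to Z$ onto a weighted $R$-algebra such that $\gr Z$ is regular and $\gr P\to\gr Z$ is onto. Let $I$ be its kernel and put $J=\gr I$. Define
$$H^2_+(P)=H^2(F^1C(P)),\qquad H^2(P,I)=H^2\bigl(\mathrm{fib}(F^1C(P)\to F^1C(Z))\bigr).$$

The complex $\dR_{\gr Z/R}/\Fil^2$ has the standard model $\gr P/J^2\to\Omega/J\Omega$, and the differential of $\gr P$ is injective in positive weights. By Proposition \ref{graded} and completeness, both complexes in the display are concentrated in degree $2$. Their cohomology groups are complete filtered groups, and for $d\geq1$
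\begin{equation}\label{gr}
\gr^dH^2_+(P)=\fl\otimes(\Omega/d\gr P)_d,\qquad \gr^dH^2(P,I)=\fl\otimes(J\Omega/d(J^2))_d.
\end{equation}
If $\gr^0Z=k$, then $F^1C(Z)=C(Z)$ by Proposition \ref{vanish}, and we get an exact sequence
\begin{equation}\label{exact}
0\to H^1(Z)\to H^2(P,I)\to H^2_+(P).
\end{equation}

An element $g\in F^1P$ is a point of $G$. Its compatible systems of $p$-power division points form a $T_pG$-torsor, whose class $c(g)\in H^1(F^1R\Gamma_{\syn}(P,\cE))$ is additive for the group law of $G$.

\begin{defi}
For $f\in P^\times$ the \emph{symbol} $\{f,g\}\in H^2_+(P)$ is the product $c_1(f)c(g)$. For $f\in1+I$ the relative Chern class of $f$ defines in the same way a symbol in $H^2(P,I)$.
\end{defi}

Symbols are natural, multiplicative in $f$ and additive in $g$. A bar will denote the class of an element in the relevant graded piece.

\begin{prop}\label{lead}
For a suitable trivialization of $\fl$ the following holds. If $h\in I\cap F^aP$ and $g\in F^bP$, where $a\geq0$ and $b\geq1$, then $\{1+h,g\}$ lies in $F^{a+b}H^2(P,I)$ and has leading term $\bar h\,d\bar g$. The same holds in $H^2_+(P)$ for any $h\in F^aP$ with $a\geq1$.
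\end{prop}

\begin{proof}
First let $g=t\in R[[t]]$, with $t$ of weight $b$. Then $F^1=F^b$, and
$$\gr^bR\Gamma_{\syn}(R[[t]],\cE)=(\fl\otimes Rt)[-1].$$
So $c(t)$ has leading term $\epsilon\otimes t$ for some $\epsilon\in\fl$. Changing $b$ only reindexes the filtration and does not change $\epsilon$. If $\epsilon$ were not a generator, then $c(t)$ would vanish over $k[t]/t^2$, where $F^1$ has only one graded piece. But $t$ is not divisible by $p$ in $G(k[t]/t^2)$. So $\epsilon$ generates $\fl$.

Now take the universal case $P=R[[y,t]]$, $I=(y)$, with $y,t$ of weights $a,b$. The relative Chern class of $1+y$ lies in $F^a$, so the symbol lies in $F^{a+b}$. Since $P\to P/I$ splits, we may compute its leading term in $H^2_+(P)$. As $\varphi$ vanishes on $\gr^b$, multiplication by $c_1(1+y)$ on that piece is multiplication by its image in $N^{\geq1}/N^{\geq2}$. By (B), the leading term is $\pm\epsilon$ times the component of weight $a+b$ of
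$$-\frac{t\,dy}{1+y}\equiv y\,dt+\frac{yt\,dy}{1+y}\qquad\text{modulo exact forms}.$$
The right side lies in $J\Omega$. If $a>0$, its last term has weight greater than $a+b$. If $a=0$, that term maps under $y\mapsto\bar h$, $t\mapsto\bar g$ to a multiple of $d\bar h$. Apart from this universal case we only use variables of positive weight, and the assertion is meant for such $P$. Then $\bar h\in R$ and $d\bar h=0$.
\end{proof}

From now on the $t_i$ have weight $1$ unless stated otherwise.

\begin{defi}
A system $f=(f_1,\dots,f_m)$ of units of $P$ is \emph{closed} if $\sum_i\{f_i,t_i\}=0$ in $H^2_+(P)$. If moreover $\gr^0Z=k$ and all $f_i$ lie in $1+I$, then by (\ref{exact}) the sum of the relative symbols is an element $\xi(f)\in H^1(Z)$.
\end{defi}

Let $(Z,\fn)$ be a complete regular local $R$-algebra with residue field $R/\fm=k$, filtered by the powers of $\fn$. We have $H^{-1}(L_{\gr Z/R})=\fm/\fm^2\otimes_k\gr Z$. Projection to $\gr^1C(Z)$ therefore defines a homomorphism
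$$h:H^1(Z)\to\fl\otimes_R\fm/\fm^2\otimes_k\fn/\fn^2.$$

\begin{defi}
A class $\xi\in H^1(Z)$ is \emph{nondegenerate} if $h(\xi)$ defines an isomorphism $(\fn/\fn^2)^*\to\fl\otimes\fm/\fm^2$. We then call $(Z,\xi)$ a \emph{critical pair}. An isomorphism of critical pairs is an isomorphism of $R$-algebras which preserves the classes.
\end{defi}

\begin{prop}\label{darboux}
Let $P\to Z$ send the $t_i$ to a regular system of parameters. Every $\xi\in H^1(Z)$ equals $\xi(f)$ for some closed system with $f_i\in1+I$. The class $\xi(f)$ is nondegenerate if and only if $m=n$ and the elements $f_i(0)-1$ generate $\fm$. In that case $I=(f_1-1,\dots,f_n-1)$.
\end{prop}

\begin{proof}
Here $J=\fm[t]$. By (\ref{gr}) and Proposition \ref{lead}, each element of $\gr^dH^2(P,I)$ is the leading term of some $\sum\{1+h_i,t_i\}$ with $h_i\in I\cap F^{d-1}P$. Successive approximation writes the image of $\xi$ as $\sum\{f_i,t_i\}$, and $f$ is closed by (\ref{exact}). Proposition \ref{lead} also gives $h(\xi(f))=\pm\sum(f_i(0)-1)\otimes t_i$, which proves the second assertion. For the last one, note that the leading forms of the $f_i-1$ generate $J$.
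\end{proof}

The next result measures the extent to which $f$ is determined by $\xi$. Its conclusion concerns the form $V$ itself, and is stronger than the statement that the derivatives of $V$ vanish modulo $\fm$.

\begin{prop}\label{unique}
Let $(Z,\xi)$ be a critical pair, presented in two ways as in Proposition \ref{darboux}, by maps $\rho,\rho':P\to Z$ and closed systems $f,f'$. Suppose that for some $d\geq2$ and $V\in R[t]_d$
$$f_i'/f_i\equiv1+\partial V/\partial t_i\pmod{F^dP}\qquad(1\leq i\leq n).$$
Then $\rho\equiv\rho'$ modulo $\fn^d$, and $V$ has coefficients in $\fm$.
\end{prop}

\begin{proof}
Put $x_i=f_i(0)-1$ and $z_i=\rho'(t_i)-_G\rho(t_i)$. Suppose that all $z_i$ lie in $\fn^e$, where $1\leq e\leq d$, and lift their classes in $\fn^e/\fn^{e+1}$ along $\rho$ to forms $\zeta_i\in R[t]_e$. Let $\tilde P=R[[t,s]]$ with $s_1,\dots,s_n$ of weight $e$, and map it to $Z$ by $t_i\mapsto\rho(t_i)$, $s_i\mapsto z_i$. The kernel $\tilde I$ has associated graded ideal
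$$\tilde J=(\fm,s_1-\zeta_1,\dots,s_n-\zeta_n).$$
The map $\rho$ factors through $\tilde P$ by $t\mapsto t$, and $\rho'$ by $t\mapsto t+_Gs$. This gives two expressions for the image of $\xi$ in $H^2(\tilde P,\tilde I)$. Subtracting them, we get
$$\sum_i\{f_i'(t+_Gs)/f_i(t),\,t_i\}+\sum_i\{f_i'(t+_Gs),\,s_i\}=0.$$

Put $V_e=V$ if $e=d$, and $V_e=0$ otherwise. Since $f_i'(t+_Gs)\equiv f_i'(t)$ modulo $F^e$, Proposition \ref{lead} shows that the class of the left side in $\gr^e$ is the differential of $V_e+\sum x_is_i$. By (\ref{gr}), this polynomial lies in $\tilde J^2$. Substituting $s_i=\zeta_i$ gives
$$V_e+\sum_ix_i\zeta_i\in\fm^2[t].$$
The $x_i$ are a basis of $\fm/\fm^2$. So for $e<d$ we find $\zeta_i\in\fm[t]$, that is, $z_i\in\fn^{e+1}$. By induction we reach $e=d$, where the same relation gives $V\in\fm[t]$.
\end{proof}

\begin{prop}\label{rigid}
If $(Z,\xi)$ is a critical pair, then $Z$ is a finite extension of $R$, and the map $H^1(Z)\to H^1(Z[[s_1,\dots,s_r]])$ is bijective for every $r$.
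\end{prop}

\begin{proof}
Suppose that $Z/\fm Z$ has positive dimension. Normalizing a curve in it, we get a local map $Z\to B=k'[[s]]$ which kills $\fm$ but not $\fn$. Let $e$ be the least valuation of an element in the image of $\fn$. The map is filtered if the parameters of $Z$ are given weight $e$.

By Proposition \ref{graded} we have $H^0(\gr^dC(B))=0$ for $d\geq1$, and $\fl\otimes\fm/\fm^2\otimes_kk's^e$ injects into $H^1(\gr^eC(B))$. The image of $h(\xi)$ in this subgroup is nonzero, since $\xi$ is nondegenerate. So $H^1(F^eC(B))\neq0$. On the other hand $F^1C(B)=0$ by Proposition \ref{vanish}, whence $H^1(F^eC(B))=H^0(F^1C(B)/F^e)=0$. This contradiction shows that $Z$ is finite over $R$.

Both rings are domains of dimension $n$. So $R\to Z$ is injective and generically \'etale, and $Z$ is $p$-torsion free. The complex $L_{Z/R}$ is given by a map between free $Z$-modules of rank $n$ which is generically bijective, so it is concentrated in degree $0$. Now filter $Z[[s_1,\dots,s_r]]$ by giving weight $0$ to $Z$ and weight $1$ to the $s_j$. Then $L_{Z[s]/R}$ is concentrated in degree $0$, and the differential is injective in positive weights. By Proposition \ref{graded}, $F^1C(Z[[s]])$ is concentrated in degree $2$. This proves the second assertion.
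\end{proof}

\section{Thom spectra and Hochschild cohomology}

The description of atomic algebras as Thom spectra is due to Hopkins and Lurie \cite[\S3]{HL}. We derive it in a form which allows tori of any rank.

Let $T=(S^1)^m$, so that $E^0(BT)=P$, and let $\mu_i:S^2\times BT\to BT$ be the action of the $i$th bottom cell. For any spectrum $Y$, pulling back along $\mu_i$ and taking the component of the top cell of $S^2$ gives a homomorphism $\partial_i:\tilde Y^2(BT)\to Y^0(BT)$, natural in $Y$. We apply this to the spectrum of units $gl_1E$.

\begin{defi}
The \emph{characteristic series} of a pointed map $Q:BT\to B^2GL_1E$ is the system of units $f_i=\partial_iQ\in P^\times$.
\end{defi}

The Atiyah--Hirzebruch spectral sequence for such maps is concentrated in even degrees. So their homotopy classes form a complete filtered group, with graded pieces $(R^\times)^m$ and $R[t]_d$ for $d\geq2$. The image of $Q$ in the first piece is $f(0)$. On ordinary cohomology $\partial_i$ is $\partial/\partial t_i$. Hence, if $Q$ is trivial on the $(2d-2)$-skeleton and has leading term $V\in R[t]_d$, then
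\begin{equation}\label{der}
f_i\equiv1+\partial V/\partial t_i\pmod{F^dP}.
\end{equation}

A map $Q$ defines a local system $\mathcal L_Q$ on $BT$ of presentable $E$-linear $\infty$-categories, with fibre $\Mod_E$. Its colimit is the category of right modules over the Thom spectrum $A_Q$ of $\Omega Q$; see \cite{CCRY}. By \cite[\S4.8.5]{Lur}, an $E$-algebra map $A_Q\to A$ is therefore the same as an object
$$M\in\lim_{BT}\mathrm{Fun}_E(\mathcal L_Q,\Mod_A)$$
together with an identification of its value at the base point with $A$. Pairs $(Q,M)$ are classified by pointed maps from $BT$ to the total space of a fibration
$$BGL_1A\to X_A\to B^2GL_1E,$$
whose boundary map is induced by the unit of $A$; compare \cite{AB}.

Let $A$ be atomic. Then $\pi_2X_A=1+\fm$ and $\pi_{2d}X_A=\fm\,\pi_{2d-2}E$ for $d\geq2$, and the other homotopy groups vanish. Consequently every map to $X_A$ from a subcomplex of $BT$ extends to $BT$. For $d\geq2$, a map on the $2d$-skeleton can be altered on the top cells so as to change $Q$ by any element of $\fm[t]_d$.

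\begin{defi}
A \emph{chart} of $A$ is a pointed map $\gamma:BT\to X_A$. It is a \emph{presentation} if $m=n$ and the elements $f_i(0)-1$ generate $\fm$.
\end{defi}

Presentations exist, and the generators $f_i(0)-1$ can be prescribed. Let $Q$ be any map with $m=n$ for which these elements generate $\fm$. The homology of $T$ with the corresponding twisted coefficients $\pi_*E$ is the Koszul homology of a regular sequence, so $A_Q$ is atomic. In particular a presentation of $A$ gives an equivalence $A_Q\simeq A$.

\begin{prop}\label{center}
Let $\gamma=(Q,M)$ be a chart of an atomic algebra $A$, with characteristic series $f$, and put $Z_\gamma=\pi_0\mathrm{End}(M)$.

$(i)$ The map $P\to Z_\gamma$ is onto. Its kernel $I$ satisfies $\gr I=\fm[t]$ and contains the elements $f_i-1$. In particular $Z_\gamma$ is a regular local ring with parameters $t_1,\dots,t_m$.

$(ii)$ There is an $R$-algebra map $\theta_\gamma:\pi_0THH_E(A)\to Z_\gamma$, compatible with restriction to subtori. It is an isomorphism if $\gamma$ is a presentation.

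$(iii)$ The space of $E$-algebra maps between two atomic algebras is empty or connected.
\end{prop}

\begin{proof}
$(i)$ The spectrum $\mathrm{End}(M)$ consists of the sections over $BT$ of a local system of $E$-algebras with fibre $A$. Its Atiyah--Hirzebruch spectral sequence is concentrated in even degrees, and is the reduction modulo $\fm$ of the one for $E^*(BT)$. This gives the surjectivity and $\gr I$.

Next pull back along $\mu_i$ and take the limit over $BT$. The result is a local system of categories on $S^2$, clutched by the automorphism $f_i^{\pm1}$ of the identity functor. It has the section $\mu_i^*M$, whose value at the base point is $M$. So $f_i$ acts on $M$ as the identity.

$(ii)$ The spectrum $THH_E(A)$ consists of the endomorphisms of the identity functor of $\Mod_A$, and $\theta_\gamma$ is given by composing with $M:\Mod_{A_Q}\to\Mod_A$. For a presentation this functor is an equivalence.

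$(iii)$ Maps $A_Q\to A'$ are pointed sections of a fibration over $BT$ with fibre $BGL_1A'$. The base has only even cells and the fibre has only odd homotopy groups, so any two sections are homotopic.
\end{proof}

\section{Characteristic series}

This section compares the two sides.

\begin{theorem}\label{closed}
A system of units $f_1,\dots,f_m\in R[[t_1,\dots,t_m]]$ is the characteristic series of a pointed map $BT\to B^2GL_1E$ if and only if $\sum_i\{f_i,t_i\}=0$.
\end{theorem}

We begin with one implication in a special case.

\begin{prop}\label{one}
Let $E$ be the Lubin--Tate spectrum of $\widehat{\mathbb G}_m$ over an uncountable algebraically closed field $\kappa$. Then every characteristic series is closed.
\end{prop}

\begin{proof}
Put $W=W(\kappa)$, $q_i=1+t_i$ and $\ft=(t_1,\dots,t_m)$. Let $\psi$ be the endomorphism of $P$ which is the Frobenius $\sigma$ on $W$ and sends $q_i$ to $q_i^p$. By \cite[Theorem 1.9]{Rez} there is a map of spectra $gl_1E\to E$ which induces on $P^\times$ the homomorphism
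$$\ell(x)=\tfrac1p\log(x^p/\psi x).$$
On $E$-cohomology $\partial_i$ is the invariant derivation $q_i\partial/\partial q_i$. So a characteristic series satisfies
\begin{equation}\label{dwork}
\ell(f_i)=q_i\,\partial U/\partial q_i\qquad(1\leq i\leq m)
\end{equation}
for a unique $U=U(f)\in\ft$. Let $\mathcal D$ be the group of all systems of units with this property.

Fix $N\geq3$, and let $\Sigma(f)$ be the class of $\sum\{f_i,t_i\}$ in $H=H^2_+(P)/F^N$. It depends only on $f$ modulo $\ft^{N-1}$. By (\ref{gr}), $H$ is a finite iterated extension of finitely generated $W$-modules. It is thus derived $p$-complete with bounded torsion, and so $\bigcap p^rH=0$. In particular $\Sigma$, like $\ell$, kills Teichm\"uller constants. We must show that $\Sigma$ kills characteristic series.

\emph{Step 1: dilogarithms.} For $c\in\kappa\setminus\{0,1\}$ and $\lambda\in\mathbb Z^m$, put $x=[c]q^\lambda$ and let $s(c,\lambda)$ be the system with entries $(1-x)^{\lambda_i}$. Then $\Sigma(s(c,\lambda))$ is the class of $c_1(1-x)c_1(x)$, which is zero by (D). The series
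$$\mathrm{li}_j(X)=\sum_{p\nmid r}\frac{X^r}{r^j}=\lim_{a\to\infty}\frac1{1-X^{p^a}}\sum_{r<p^a,\ p\nmid r}\frac{X^r}{r^j}$$
belongs to the $p$-completion of $\Zp[X,(1-X)^{-1}]$, so it can be evaluated at $x$. We have $\ell(1-x)=-\mathrm{li}_1(x)$. Therefore $s(c,\lambda)\in\mathcal D$, with $U(s(c,\lambda))=\mathrm{li}_2([c])-\mathrm{li}_2([c]q^\lambda)$.

\emph{Step 2: these elements generate $\ft/(p\ft+\ft^N)$ as an abelian group.} For fixed $\lambda$ they define a morphism from $\mathbb A^1\setminus\{1\}$ to this vector group. Its expansion at $c=0$ is
$$-\sum_{p\nmid r}c^r(q^{r\lambda}-1)/r^2.$$
Irreducible subvarieties through the origin generate a Zariski closed subgroup. If that subgroup were proper, it would be killed by a nonzero additive polynomial $\sum_a\alpha_a^{p^a}$, where the $\alpha_a$ are linear forms. The coefficient of $c^{p^a}$ in the expansion then gives $\alpha_a(q^\lambda-1)=0$ for all $a$ and $\lambda$. But the elements $q^\lambda-1$ span the vector space, so all $\alpha_a$ vanish.

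\emph{Step 3: for $f\in\mathcal D$ the class $\Sigma(f)$ is fixed by $\mathrm{Aut}(\kappa)$.} By Step 2 there are products $s_0,s_1,\dots$ of systems $s(c,\lambda)^{\pm1}$ with $U(f)\equiv\sum p^jU(s_j)$ modulo $\ft^N$. Divide their entries by Teichm\"uller constants so that they become $1$ modulo $(p,\ft)$. Then $s=\prod s_j^{p^j}$ converges, and $\Sigma(s)\in\bigcap p^rH=0$. The system $g=f/s$ satisfies $\ell(g_i)\in\ft^{N-1}$.

The kernel of $\ell$ on $W^\times$ consists of the elements $\pm[c]$. On $(1+\ft^j)/(1+\ft^{j+1})$ the map $\ell$ acts as $1-p^{j-1}\sigma$. This is injective for $j\geq2$, and for $j=1$ its kernel consists of the linear forms with coefficients in $\Zp$. It follows that $g_i\equiv\pm[c_i]q^{\nu_i}$ modulo $\ft^{N-1}$, with $\nu_i\in\Zp^m$. So $\Sigma(f)$ is the value of $\Sigma$ on the system $(\pm q^{\nu_i})$, which is fixed by $\mathrm{Aut}(\kappa)$.

\emph{Step 4.} The group $\mathrm{Aut}(\kappa)$ acts on $E$ by $E_\infty$ maps, and the homomorphism $Q\mapsto\Sigma(\partial Q)$ is equivariant. By Step 3 it factors through the coinvariants of the group of pointed maps from the $(2N-2)$-skeleton of $BT$ to $B^2GL_1E$. That group is an iterated extension of copies of $W$ and $W^\times$, so it suffices to show that these have no coinvariants.

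Call a Witt vector generic if its components are algebraically independent over $\mathbb F_p$. Since $\kappa$ is uncountable, all generic vectors are conjugate. Given $a$ in $W$ (or $W^\times$), choose $w$ with components algebraically independent over the field generated by those of $a$. Then $w$ and $a+w$ (or $aw$) are both generic. Hence $a$ is trivial in the coinvariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Localize $E$ at the prime ideal $pR$, and then at $K(1)$. By the chromatic Nullstellensatz \cite{BSY}, every nonzero $K(1)$-local $E_\infty$ ring maps to the Lubin--Tate spectrum $E'$ of $\widehat{\mathbb G}_m$ over some algebraically closed field $\kappa$. We may take $\kappa$ uncountable. This gives an $E_\infty$ map $E\to E'$. The map $R/p\to\kappa$ factors through the fraction field of $R/p$. So $R\to W=W(\kappa)$ is injective modulo every power of $p$.

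We claim that the $p$-divisible group $G_W$ splits. Its connected part is $\mu_{p^\infty}$, so it is classified by a Serre--Tate parameter $\tau:\Zp^{n-1}\to1+pW$. The total power operation of $E$ defines an isogeny of degree $p$ out of $G$ over the quotient of $E^0(B\Sigma_p)$ by the transfer ideal \cite{Str,AHS}. For $E'$ this quotient is $W$, and the operation is $\psi$. Base change therefore gives an isogeny $G_W\to\sigma^*G_W$ of degree $p$ which is the $p$th power map on $\mu_{p^\infty}$. It is an isomorphism on \'etale quotients, so $\tau^p=\sigma\circ\tau\circ\alpha$ for some $\alpha\in GL_{n-1}(\Zp)$. Thus, if $\tau$ takes values in $1+p^jW$, it takes values in $1+p^{j+1}W$. So $\tau=1$, as claimed.

A retraction $G_W\to\mu_{p^\infty}$ now gives a filtered map
$$C(R[[t]])\to\Zp(2)(W[[t]]).$$
Over $W[[t]]$ the torsor defining $c(t_i)$ is induced from the corresponding torsor for the connected part of $G_W$. So this map takes symbols to symbols. By Proposition \ref{lead}, its effect on $\gr^dH^2_+$ is, up to a unit, the map $R\to W$ tensored with the finitely generated abelian group $(\Omega^1_{\mathbb Z[t]}/d\mathbb Z[t])_d$. It is therefore injective on $H^2_+$. A characteristic series for $E$ maps to one for $E'$, so it is closed by Proposition \ref{one}.

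Conversely, let $f$ be closed. Dividing by a characteristic series, we may assume that $f(0)=1$. Suppose that $f_i=1+h_i$ with $h_i\in F^{d-1}P$, where $d\geq2$. By (\ref{gr}) and Proposition \ref{lead}, $\sum\bar h_i\,dt_i=dV$ for some $V\in R[t]_d$. By (\ref{der}) we can divide $f$ by the characteristic series of a map with leading term $V$, and obtain a closed system congruent to $1$ modulo $F^dP$. The sum of the maps chosen in this way converges, and its characteristic series is $f$.
\end{proof}

\section{The classification}

Let $A$ be atomic and put $Z_A=\pi_0THH_E(A)$. By Theorem \ref{closed} and Proposition \ref{center}, a chart $\gamma$ with characteristic series $f$ determines a class $\xi_\gamma=\xi(f)\in H^1(Z_\gamma)$.

\begin{prop}\label{indep}
For a presentation $\gamma$, the class $\xi_A=\theta_\gamma^{-1}\xi_\gamma\in H^1(Z_A)$ is nondegenerate and does not depend on $\gamma$.
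\end{prop}

\begin{proof}
It is nondegenerate by Proposition \ref{darboux}. Given two presentations $\gamma$ and $\gamma'$, extend the map $BT\vee BT'\to X_A$ to a chart $\delta$ on $BT\times BT'$. Restriction gives maps $r:Z_\delta\to Z_\gamma$ and $r':Z_\delta\to Z_{\gamma'}$. Since $\{f,0\}=0$, they take $\xi_\delta$ to $\xi_\gamma$ and $\xi_{\gamma'}$.

The kernel of $r$ is generated by the $n$ variables belonging to $T'$, and $r\theta_\delta=\theta_\gamma$ is an isomorphism. So $\theta_\delta$ extends to a surjection $Z_A[[s_1,\dots,s_n]]\to Z_\delta$. Both rings are regular of dimension $2n$, so this is an isomorphism. By Proposition \ref{rigid}, $\xi_\delta=\theta_\delta(\xi)$ for some $\xi\in H^1(Z_A)$. Applying $r$ and $r'$ gives $\xi_\gamma=\theta_\gamma(\xi)$ and $\xi_{\gamma'}=\theta_{\gamma'}(\xi)$.
\end{proof}

\begin{theorem}\label{main}
The assignment $A\mapsto(Z_A,\xi_A)$ is an equivalence from the homotopy category of atomic $E$-algebras to the groupoid of critical pairs. It is compatible with isomorphisms of Lubin--Tate spectra.
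\end{theorem}

\begin{proof}
A map of atomic algebras is an equivalence and carries presentations to presentations, so the assignment is a functor. The points $t_i\in G(P)$ are induced by the projections $BT\to BS^1$ and do not depend on the coordinate. This gives the last statement.

There is at most one morphism between two objects on either side. For algebras this is Proposition \ref{center}$(iii)$. If $\alpha$ is an automorphism of a critical pair, apply Proposition \ref{unique} with $\rho'=\alpha\rho$, $f'=f$ and $V=0$, for every $d$. It shows that $\alpha$ is the identity. So it remains to prove that the functor is bijective on isomorphism classes.

Let $(Z,\xi)$ be a critical pair. By Proposition \ref{darboux}, $Z=P/(f_1-1,\dots,f_n-1)$ and $\xi=\xi(f)$ for a closed system $f$ such that the $f_i(0)-1$ generate $\fm$. By Theorem \ref{closed}, $f$ is the characteristic series of a map $Q$. The algebra $A_Q$ is atomic, and its tautological presentation shows that its critical pair is $(Z,\xi)$.

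Suppose now that $A$ and $A'$ have isomorphic critical pairs. Choose presentations $\gamma,\gamma'$ whose maps $Q,Q'$ agree on the $2$-skeleton. Assume inductively that they agree on the $(2d-2)$-skeleton, and let $V\in R[t]_d$ be the leading term of $Q'-Q$. By Proposition \ref{indep}, the two characteristic series present the same critical pair. By (\ref{der}) and Proposition \ref{unique}, $V$ lies in $\fm[t]_d$. We can therefore alter $\gamma'$ on the $2d$-cells so that $Q'$ agrees with $Q$ on the $2d$-skeleton, and extend it again to $BT$. The process is eventually constant on each skeleton. In the limit we obtain a presentation of $A'$ with $Q'\simeq Q$. Hence $A'\simeq A_Q\simeq A$.
\end{proof}

\begin{rem}
The finiteness of $Z_A$ over $R$, which we obtained on the way in Proposition \ref{rigid}, was expected in \cite[\S5]{An1}.
\end{rem}

We turn to structures over the sphere. By a \emph{Morava $K$-theory of height $n$} we mean an $A_\infty$ ring spectrum $K$ with $\pi_*K\cong k[u^{\pm1}]$ as a graded ring, where $|u|=2$ and $k$ is algebraic over $\mathbb F_p$, whose underlying spectrum is a wedge of suspensions of $K(n)$. By \cite[Proposition 1.8]{HS}, the last condition holds for some $n$ unless $K$ is a generalized Eilenberg--MacLane spectrum. No commutativity is assumed beyond that of $\pi_*K$.

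\begin{prop}\label{canon}
For such a $K$, the formal scheme $\Gamma_K=\mathrm{Spf}\,K^0(\mathbb CP^\infty)$ is a formal group of height $n$. The ring spectrum $K$ is naturally an atomic algebra over the Lubin--Tate spectrum of $(k,\Gamma_K)$. If $K$ is given as an atomic algebra, this recovers the given structure.
\end{prop}

\begin{proof}
Let $E_n$ be the Lubin--Tate spectrum of the Honda group over $\mathbb F_{p^n}$, with periodicity element $v$ satisfying $v^{p^n-1}=v_n$. Let $S$ be the pro-$p$ group of strict automorphisms of the Honda group. We first show that the ring $N=\pi_*(K\wedge E_n)=N_0[v^{\pm1}]$ is commutative.

As an $S$-module, $K(n)_*E_n$ consists of the locally constant functions $S\to\mathbb F_{p^n}[v^{\pm1}]$, and $\pi_*E_n$ maps onto the constants \cite[\S6.2]{Rav}. The module $N$ is a sum of shifts of this one. Hence $N^S$ is generated by $\pi_*K$ and the central image of $\pi_*E_n$, and $v^{p^n-1}$ lies in $\pi_*K$. So $N_0^S$ is commutative, generated by $k$, $\mathbb F_{p^n}$ and the element $v/u$, whose $(p^n-1)$st power lies in $k^\times$. It is thus a finite \'etale $k$-algebra.

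Choose a cofinal chain $S=S_0\supset S_1\supset\cdots$ of open subgroups, each normal of index $p$ in the preceding one. Assume that $B=N_0^{S_j}$ is commutative and finite \'etale, and let $g$ generate $S_j/S_{j+1}$. The ring $B'=N_0^{S_{j+1}}$ is a free $\mathbb F_p[S_j/S_{j+1}]$-module, so it contains an element $x$ with $gx=x+1$. If $y\in B'$ and $(g-1)^ry=b\in B$ with $r<p$, then $(g-1)^r$ kills $y-b\binom xr$. Therefore $B$ and $x$ generate $B'$. The commutator with $x$ is a derivation of $B$, and it vanishes because $B$ is perfect. Finally $x^p-x\in B$. So $B'$ is commutative and finite \'etale, and by induction $N$ is commutative.

Let $Y$ be a homotopy commutative ring spectrum with $(E_n)_*Y$ even and free. Then $\pi_*(K\wedge Y)$ embeds in $N\otimes_{\pi_*E_n}(E_n)_*Y$, so it is commutative. This applies to $MU$, to the duals of products of projective spaces, and to their smash products. The usual theory of complex orientations is thus available for $K$. In particular $\Gamma_K$ is a formal group, and its height is $n$ because it becomes isomorphic to the Honda group over $N_0$.

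Let $E$ be the Lubin--Tate spectrum of $(k,\Gamma_K)$. By Landweber exactness, $\pi_0(K\wedge E)$ classifies the isomorphisms between $\Gamma_K$ and $G$ over $k\otimes R$. It is ind-\'etale over $k\otimes k$, and hence over $k$. The identity of $\Gamma_K$ defines a $k$-point. Invert in the $E$-algebra $K\wedge E$ all the idempotents which equal $1$ at that point. The result is an atomic $E$-algebra $K'$, and the natural ring map $K\to K'$ is an equivalence. If $K$ is already an atomic $E$-algebra, the action map $K\wedge E\to K$ induces an equivalence of $E$-algebras $K'\to K$.
\end{proof}

Let $Z$ be a complete regular local ring with residue field algebraic over $\mathbb F_p$, and let $H$ be a one-dimensional formal group over $Z$ whose reduction has height $n$. By the Lubin--Tate theorem, $Z$ is canonically an algebra over the deformation ring of that reduction, and $H$ is induced from the universal deformation. So nondegeneracy makes sense for classes in $H^1_{\syn}(Z,T_pH(1))$.

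\begin{theorem}\label{sphere}
The groupoid of Morava $K$-theories of height $n$ and homotopy classes of $A_\infty$ equivalences is equivalent to the groupoid of triples $(Z,H,\xi)$, where $Z$ and $H$ are as above and $\xi\in H^1_{\syn}(Z,T_pH(1))$ is nondegenerate.
\end{theorem}

\begin{proof}
By Proposition \ref{canon} and the Goerss--Hopkins--Miller theorem, the first groupoid is that of pairs consisting of a formal group $(k,\Gamma)$ and an atomic algebra over its Lubin--Tate spectrum. The second is that of pairs consisting of a formal group $(k,\Gamma)$ and a critical pair over its deformation ring. Now apply Theorem \ref{main}.
\end{proof}

The spectrum $K(n)$ of period $2(p^n-1)$ is covered by descent. Take $E=E_n$ and $F=\mathbb F_{p^n}^\times\rtimes\mathrm{Gal}(\mathbb F_{p^n}/\mathbb F_p)$, so that $E^{hF}$ is the completed Johnson--Wilson spectrum $\widehat{E(n)}$.

\begin{cor}\label{Kn}
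The equivalence classes of $\widehat{E(n)}$-algebra structures on $K(n)$ correspond bijectively to the isomorphism classes of critical pairs which are fixed by $F$.
\end{cor}

\begin{proof}
By Galois descent, the space of these algebras is the space of homotopy fixed points of $F$ on the space of atomic $E$-algebras. By Section 4, $\mathrm{Aut}(A)$ is the fibre of $BGL_1THH_E(A)\to BGL_1A$. So the component $B\mathrm{Aut}(A)$ is simply connected, and its nonzero homotopy groups are $1+\fn$ and copies of $\fn$. Suppose that $F$ preserves this component. Then these groups have complete filtrations whose quotients are semilinear representations of $F$ over $\mathbb F_{p^n}$. Such representations have no higher cohomology. Hence the homotopy fixed points of the component form a nonempty connected space.
\end{proof}

\section{Algebra structures on $KU/p$}

Now let $E=KU^\wedge_p$, so that $R=\Zp$ and $T_pG(1)=\Zp(2)$. The atomic algebras are the $KU$-algebras with underlying module $KU/p$. By Proposition \ref{rigid}, the ring in a critical pair is the ring of integers $\cO_L$ of a finite totally ramified extension $L$ of $\Qp$. By (D) and the known $K$-theory of local fields \cite[\S VI.7]{Wei},
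$$H^1(\cO_L)=H^1(L,\Zp(2))=K_3(L;\Zp).$$
This is a finitely generated $\Zp$-module of rank $[L:\Qp]$. The map $h$ takes values in a group of order $p$.

\begin{cor}\label{KU}
The equivalence classes of $KU$-algebra structures on $KU/p$ correspond bijectively to the isomorphism classes of pairs $(L,\xi)$, where $L/\Qp$ is finite and totally ramified, $\xi\in K_3(L;\Zp)$ and $h(\xi)\neq0$. Moreover:

$(i)$ the degree zero Hochschild cohomology of the algebra is $\cO_L$;

$(ii)$ two algebras are equivalent as ring spectra if and only if their pairs are isomorphic after multiplying one class by an element of $\Zp^\times$;

$(iii)$ a field $L$ occurs if and only if $[L:\Qp]\leq p-2$ or $L\cong\Qp(\zeta_p)$.
\end{cor}

\begin{proof}
All but $(iii)$ is a special case of Theorems \ref{main} and \ref{sphere}. For $(iii)$, write $\cO_L=\Zp[[t]]/(f-1)$ with $f(0)=1+x$, where $x$ generates $p\Zp$.

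Let $p$ be odd. By (\ref{der}), the element $x$ and the coefficients of $t,\dots,t^{p-2}$ in a characteristic series can be chosen freely. This produces all the fields $\Qp((-x)^{1/e})$ with $e\leq p-2$, and these are all the totally ramified extensions of such degrees. It also produces an algebra with $[L:\Qp]>p-2$.

For any algebra with $[L:\Qp]>p-2$, the coefficients just listed are divisible by $p$ in every presentation. Altering the presentation, we may assume that $f=(1+x)(1+bt^{p-1}+\cdots)$. By (\ref{dwork}), which holds equally over $\Zp$, the form $\ell(f)\,dt/(1+t)$ is exact. So its coefficient of $t^{p-1}dt$ is divisible by $p$. That coefficient is
$$\ell(1+x)+(1-p^{p-2})b\equiv-x/p+b\pmod p.$$
Thus $-t^{p-1}/p$ is a principal unit of $\cO_L$, and $L=\Qp((-p)^{1/(p-1)})=\Qp(\zeta_p)$.

Let $p=2$. The series $-(1+t)$ is closed by (D), so it is a characteristic series. Every algebra has a presentation with $f(0)=-1$. By (\ref{der}) we then have $f=-(1+t)(1+2bt+\cdots)$, and so $L=\mathbb Q_2$.
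\end{proof}

The bound $[L:\Qp]\leq p-1$ is due to Angeltveit \cite{An1}, and the case $p=2$ of $(iii)$ to Baker and Lazarev \cite{BaL}.

\begin{rem}
Let $p$ be odd. A pair fixed by $\mathbb F_p^\times$ has $L=\Qp(\zeta_p)$, and its class is a generator of the eigenspace of $K_3(L;\Zp)$ for the Teichm\"uller character. This eigenspace is free of rank one. By Corollary \ref{Kn}, the $\widehat{E(1)}$-algebra structures on $K(1)$ form a single orbit under the Adams operations. So they are all equivalent as ring spectra, in agreement with \cite{An2}.

For $p=2$ the nondegenerate classes form the complement of a subgroup of index two in $K_3(\mathbb Q_2;\mathbb Z_2)\cong\mathbb Z_2\oplus\mathbb Z/8$. This set is not a single orbit of $\mathbb Z_2^\times$. So for $K(1)$ at the prime $2$ our result disagrees with the uniqueness statement of \cite[Theorem A]{An2}.
\end{rem}

\medskip
{\bf Concluding remarks.} The atomic algebras whose Hochschild cohomology is $E$ itself are the Azumaya algebras of \cite{HL}. By Theorem \ref{main} they correspond to the nondegenerate elements of the single group $H^1_{\syn}(R,T_pG(1))$. It is natural to expect that addition in this group corresponds to the tensor product in the Brauer group of $E$, up to Clifford algebras. We have not proved this. Our argument also says nothing about infinite height, where Proposition \ref{vanish} has no counterpart.

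\end{document}
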